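\documentclass[12pt]{amsart}
\usepackage[left=3cm,right=3cm,bottom=2cm,top=3cm]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\sfT{\mathsf{T}}
\def\Dsg{\D_{\mathrm{sg}}}
\def\op{\mathrm{op}}
\def\Lotimes{\otimes^{\mathbf{L}}}
\def\Hom{\operatorname{Hom}}
\def\RHom{\operatorname{RHom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Tate{\widehat{\operatorname{Ext}}{}}
\def\HH{\operatorname{HH}}
\def\per{\operatorname{per}}
\def\add{\operatorname{add}}
\def\stmod{\operatorname{\underline{mod}}}

\begin{document}

\title[Spherical objects in stable module categories]{Spherical objects and derived categories inside stable module categories}
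\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a field of characteristic zero. We prove that the bounded derived category of every finite dimensional $K$-algebra is a thick subcategory of the stable module category of a finite dimensional selfinjective algebra, and that every finite dimensional $K$-algebra is the quotient of a symmetric algebra by a stratifying ideal. In particular, all the triangulated categories $\sfT_w$ generated by a spherical object of negative dimension occur inside stable module categories, together with their Hom-configurations. For $w=-1$ the algebra can be chosen symmetric and the spherical object simple. Thus a non-projective simple module over a symmetric algebra may have no self-extensions in any positive degree.
\end{abstract}

\maketitle

\section{Introduction}

The oldest examples of triangulated categories with negative Calabi-Yau (CY) dimension are the stable module categories of symmetric algebras, which are $(-1)$-CY. Much of the general theory, from Riedtmann's configurations \cite{Ri} to simple-minded systems \cite{CSP}, was modelled on them. The other basic examples are the categories $\sfT_w$ generated by a $w$-spherical object, with $w\leq -1$ \cite{HJY}. Coelho Sim\~oes \cite{CS} classified the Hom-configurations and Riedtmann configurations of $\sfT_w$, and found the orbit categories $\C_{|w|}(A_n)$ inside it as perpendicular subcategories. For $w=-1$ these orbit categories are stable module categories of Nakayama algebras. This raises the question of whether $\sfT_w$ itself can be seen in the modules over a finite dimensional selfinjective algebra. More generally, which triangulated categories are thick subcategories of stable module categories?

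The known positive results leave the world of finite dimensional algebras. Happel \cite{Ha} embeds the bounded derived category of any finite dimensional algebra in the stable category of its repetitive algebra, which is infinite dimensional. Fushimi \cite{Fu} realises Hom-finite algebraic triangulated categories with a finite simple-minded system by means of selfinjective dg algebras. For ordinary algebras the expected answer was negative. A spherical object of negative dimension has no self-extensions in positive degrees, and Tachikawa's second conjecture \cite{Ta} predicted that such a module over a selfinjective algebra is projective. For symmetric algebras, that conjecture is equivalent to the absence of non-trivial stratifying ideals in indecomposable symmetric algebras \cite{CFX}.

Tachikawa's conjecture was recently disproved by OpenAI \cite{OA2}, together with the Auslander-Reiten conjecture on self-extensions \cite{OA1}, over the field $\mathbb{F}_2(q,H_1,H_2)$. These theorems provide non-projective modules whose self-extensions vanish in positive degrees. To determine the thick subcategory generated by a module, one also has to control its stable endomorphisms and its Tate cohomology in negative degrees.

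In this paper we will show that all of these can be prescribed. Over any field of characteristic zero, we construct one finite dimensional algebra $\Gamma$ with the following properties (theorem \ref{main}). For every finite dimensional algebra $\Pi$:
\begin{enumerate}
\item $\Pi$ is the quotient of the trivial extension $B$ of $\Gamma\otimes\Pi$ by a stratifying ideal;
\item $\D^b(\Pi)$ is a thick subcategory of the stable module category of a double cover of $B$.
\end{enumerate}
The second statement is a finite dimensional version of Happel's embedding. It places every $\sfT_w$ inside a stable module category. The first one, for $\Pi=K$, gives a symmetric algebra with a simple module which is $(-1)$-spherical in the stable category. So Tachikawa's conjecture fails even for simple modules.

Everything follows from the existence of a simple $\Gamma$-module $S$ with $\RHom(S,S)=K$ and $\RHom(S,\Gamma)=0$. Our starting point is Schulz's module over a quantum exterior algebra \cite{Sc}. The plan of sections 3 and 4 is adapted from \cite{OA1}: take a tensor square, pass to a trivial extension, and glue two copies of it along a bimodule built from twists of the regular bimodule. No result of \cite{OA1,OA2} is used. On its own, this plan leads to a module with self-extension algebra $K[v]$, where $v$ has degree $2$. The main new step removes $v$. We perform the gluing in a family over the $3$-sphere, twisted by its fundamental class $b$. The self-extensions are then computed by $K[v]\otimes H^*(S^3)$ with $dv=b$, and in characteristic zero this complex has cohomology $K$.

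\section{Definitions and basic properties}

Throughout, $K$ is a field of characteristic zero, $\otimes=\otimes_K$, and $D$ is the $K$-dual. Algebras are finite dimensional, unless they are dg, and modules are finitely generated left modules. We write $\Sigma$ for the shift, $R^e=R\otimes R^{\op}$, and $\per R$ for the perfect derived category. An object $X$ is \textit{exceptional} if $\Hom(X,\Sigma^iX)$ is $K$ for $i=0$ and zero otherwise. For $w\neq0$, it is \textit{$w$-spherical} if this space is $K$ for $i=0,w$ and zero otherwise.

Let $R$ be a Gorenstein algebra. Its singularity category is $\Dsg(R)=\D^b(R)/\per R$, and we put $\Tate^i_R(X,Y)=\Hom_{\Dsg(R)}(X,\Sigma^iY)$. We will use the following facts from \cite{Bu}. The category $\Dsg(R)$ is the stable category of Gorenstein projective modules. Hence it is idempotent complete, and it is $\stmod R$ when $R$ is selfinjective. If $X$ is Gorenstein projective and $Y$ is a module, then $\Tate^i_R(X,Y)=\Ext^i_R(X,Y)$ for $i>0$. In general, $\Tate^*_R(X,Y)$ is naturally the cohomology of the cone of
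\begin{equation}\label{norm}
\RHom_R(X,R)\Lotimes_RY\longrightarrow\RHom_R(X,Y).
\end{equation}

Tensor products of Gorenstein algebras are Gorenstein. If $A$ has finite global dimension, then
\begin{equation}\label{kunneth}
\Tate^*_{R\otimes A}(X\otimes M,X'\otimes M')\simeq\Tate^*_R(X,X')\otimes\Ext^*_A(M,M').
\end{equation}
For $M=M'=A$ this is seen on a complete resolution of $X$, and the general case follows by d\'evissage. For ordinary $\Ext$-groups the same formula holds for all $R$ and $A$.

Let $\B(R)$ be the full triangulated subcategory of $\Dsg(R^e)$ formed by the complexes which are perfect over $R$ on each side. The derived tensor product gives a functor $\B(R)\times\Dsg(R)\to\Dsg(R)$, exact in each variable, which we write as $(F,X)\mapsto FX$. In particular, a morphism $\beta\colon R\to\Sigma^nR$ in $\B(R)$ has a value $\beta_X\in\Tate^n_R(X,X)$ on each object $X$.

Every object of $\B(R)$ is isomorphic to a bimodule which is projective on each side. Indeed, it is isomorphic to a Gorenstein projective $R^e$-module. On each side this module is Gorenstein projective and of finite projective dimension, hence projective.

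Let $F$ be such a bimodule and $\Lambda=\left(\begin{smallmatrix}R&0\\F&R\end{smallmatrix}\right)$. This algebra is Gorenstein by \cite{Ch}. Its modules are the triples $(Y_1,Y_2,\varphi\colon FY_1\to Y_2)$. The components give exact functors $p_1,p_2\colon\Dsg(\Lambda)\to\Dsg(R)$ and a morphism of exact functors $\varphi\colon Fp_1\to p_2$.

\begin{lemma}\label{triangular}
Every morphism $FY_1\to Y_2$ in $\Dsg(R)$ is isomorphic to $\varphi_Z$ for some $Z\in\Dsg(\Lambda)$. There is a natural long exact sequence
\[
\cdots\to\Tate^i_\Lambda(Z,Z')\to\bigoplus_{j=1,2}\Tate^i_R(p_jZ,p_jZ')\xrightarrow{\ \delta\ }\Tate^i_R(Fp_1Z,p_2Z')\to\cdots,
\]
where $\delta(f_1,f_2)=\varphi_{Z'}F(f_1)-f_2\varphi_Z$.
\end{lemma}
\begin{proof}
We may take $Y_1$ and $Y_2$ Gorenstein projective. Then $FY_1$ is Gorenstein projective, being an arbitrarily high syzygy. So the morphism is represented by a module map, which defines $Z$.

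On module categories, $p_1$ and $p_2$ have left adjoints $l_1Y=(Y,FY,\mathrm{id})$ and $l_2Y=(0,Y,0)$. All four functors are exact and preserve projectives, so the adjunctions descend to singularity categories. Now apply $\Tate^*_\Lambda(-,Z')$ to the natural exact sequence $0\to l_2Fp_1Z\to l_1p_1Z\oplus l_2p_2Z\to Z\to0$.
\end{proof}

Finally, we recall the \textit{derived quotient} of an algebra $\Gamma$ by an idempotent $e$; see \cite[Section 2]{KY} and \cite{BCL}. It is a non-positive dg algebra $P$, with a morphism $\Gamma\to P$ in the homotopy category of dg algebras, such that:
\begin{enumerate}
\item[(D1)] as a complex of bimodules, $P$ is the cone of $\Gamma e\Lotimes_{e\Gamma e}e\Gamma\to\Gamma$, so that $H^0P=\Gamma/\Gamma e\Gamma$;
\item[(D2)] restriction $\D(P)\to\D(\Gamma)$ is fully faithful;
\item[(D3)] induction identifies $\per P$ with the idempotent completion of the quotient of $\per\Gamma$ by the thick subcategory generated by $\Gamma e$.
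\end{enumerate}

\section{A spherical object with a natural fundamental class}

In this section we will construct a $3$-spherical object in a singularity category, whose class of degree $3$ is the value of a morphism of bimodules.

Put $q=2$ and $E=K\langle x,y\rangle/(x^2,\,y^2,\,xy+qyx)$. This is a local selfinjective algebra of dimension four. The elements $z_i=x+q^iy$ satisfy $z_{i+1}z_i=0$, and $Ez_i$ has dimension two. Hence the modules $P_i=E$, with the maps $P_{i+1}\to P_i$ given by right multiplication by $z_i$, form a complete resolution of $N=E/Ez_0$.

The module $N$ has basis $\bar1,\bar y$, and $z_i$ acts on it by $\bar1\mapsto(q^i-1)\bar y$ and $\bar y\mapsto0$. This map vanishes only for $i=0$. We recover Schulz's calculation:
\begin{equation}\label{schulz}
\Tate^i_E(N,N)=\begin{cases}K&\text{if }i=0,1,\\0&\text{otherwise.}\end{cases}
\end{equation}
The AR-translate $\tau N=D(E/z_0E)$ is a non-semisimple module of dimension two killed by $x+y$. So $\tau N\simeq N$.

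Let $G_0=E\oplus N$ and $C_0=\End_E(G_0)^{\op}$. Let $e$ and $f$ be the idempotents corresponding to $E$ and $N$, and let $s_0$ be the simple top of $C_0f$.

\begin{lemma}\label{C0}
The algebra $C_0$ has injective dimension at most two on each side. The module $s_0$ is exceptional in $\D^b(C_0)$, and $\RHom_{C_0}(s_0,C_0)\simeq\Sigma^{-2}Ds_0$.
\end{lemma}
\begin{proof}
The injective module $D(eC_0)\simeq\Hom_E(G_0,DE)$ is projective. The presentation $P_1\to P_0\to N$ gives an exact sequence
\[
0\to\Hom(G_0,\tau N)\to\Hom(G_0,DE)\to\Hom(G_0,DE)\to D(fC_0)\to0.
\]
Since $\tau N\simeq N$, this is a projective resolution. The same argument applies to $DN$ over $E^{\op}$, which proves the first statement.

By \eqref{schulz} in degrees $i\leq0$, applying $\Hom(G_0,-)$ to $\cdots\to P_1\to P_0\to N$ gives a projective resolution
\begin{equation}\label{res}
\cdots\to C_0e\to C_0e\to C_0f\to s_0\to0.
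\end{equation}
So $s_0$ is exceptional. It also follows that $\Ext^j(s_0,C_0)$ vanishes for $j=0,1$ and equals $\Ext^{j-1}_E(N,G_0)$ for $j\geq2$. Now use \eqref{schulz} again.
\end{proof}

\begin{lemma}\label{injective}
The restriction map $\HH^2(C_0)\to\HH^2(eC_0e)=\HH^2(E)$ is injective.
\end{lemma}
\begin{proof}
By \eqref{res}, the ideal $I=C_0eC_0$ has a projective resolution with terms in $\add C_0e$. Hence $I\simeq C_0e\Lotimes_EeC_0$ and $\Ext^*_{C_0^e}(I,C_0)\simeq\HH^*(E)$. We have $C_0/I=s_0\otimes Ds_0$, and lemma \ref{C0} gives
\[
\RHom_{C_0^e}(C_0/I,C_0)\simeq\RHom_{C_0^{\op}}(Ds_0,\RHom_{C_0}(s_0,C_0))\simeq\Sigma^{-2}K.
\]
So there is an exact sequence
\[
\HH^1(C_0)\to\HH^1(E)\to K\to\HH^2(C_0)\to\HH^2(E),
\]
and it is enough to see that the first map is not surjective.

Let $\partial$ be the derivation of $E$ with $\partial x=0$ and $\partial y=y$. If its class were in the image, then $\partial$ would extend to a derivation of $C_0$ killing $e$ and $f$. This extension preserves $eC_0f=N$. As $z_0N=0$, we would get $0=\partial(z_0\bar1)=\bar y+z_0\partial(\bar1)=\bar y$, a contradiction.
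\end{proof}

Let $V_0=C_0f\otimes fC_0$, and let $\mu_0\colon V_0\to C_0$ be the multiplication.

\begin{lemma}\label{zero}
The map $\Ext^2_{C_0^e}(C_0,V_0)\to\HH^2(C_0)$ induced by $\mu_0$ is zero.
\end{lemma}
\begin{proof}
By lemma \ref{injective}, it suffices to show that $\HH^2(E,eV_0e)\to\HH^2(E)$ is zero. We have $fC_0e=\Hom_E(N,E)=z_{-1}E$. Thus $eV_0e=N\otimes z_{-1}E$ has basis $a,ya,ay,yay$, where $a=\bar1\otimes z_{-1}$, and
\[
xa=-ya,\quad ax=-q^{-2}ay,\quad\mu_0(ya)=yx,\quad\mu_0(ay)=-qyx,\quad\mu_0(yay)=0.
\]

Represent a class by a square zero extension of $E$ by $eV_0e$, and lift $x$ and $y$ to it. The elements $u=x^2$, $v=y^2$ and $r=xy+qyx$ lie in $eV_0e$. By associativity,
\[
xu=ux,\qquad yv=vy,\qquad uy-q^2yu=xr-qrx.
\]
Write $u=u_0a+u_1ya+u_2ay+u_3yay$, and similarly for $v$ and $r$. The first equation gives $u_0=0$ and $u_1=q^2u_2$, and the second gives $v_0=0$. The left hand side of the third is therefore zero, so that $r_0=0$ and $r_1=qr_2$. Consequently $\mu_0(r)=0$, while $\mu_0(u)$ and $\mu_0(v)$ are multiples of $yx$.

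Now push the extension out along $\mu_0$, and write its kernel as $tE$. Replace the lifts by $x+\alpha ty$ and $y+\alpha'tx$, with $\alpha,\alpha'\in K$. This changes $x^2$ by $\alpha(1-q)tyx$ and $y^2$ by $\alpha'(1-q)tyx$, and leaves $xy+qyx$ unchanged. For suitable $\alpha$ and $\alpha'$ all three relations hold, so the extension splits.
\end{proof}

Let $C=C_0\otimes C_0$ and $s=s_0\otimes s_0$. Then $C$ is Gorenstein, and $s$ is a one-dimensional module which is exceptional in $\D^b(C)$.

\begin{prop}\label{beta}
The object $s$ is $3$-spherical in $\Dsg(C)$, and there is a morphism $\beta\colon C\to\Sigma^3C$ in $\B(C)$ with $\beta_s\neq0$.
\end{prop}
\begin{proof}
We have $\RHom(s,C)\simeq\Sigma^{-4}Ds$ and $Ds\Lotimes_Cs\simeq D\RHom(s,s)=K$. So the first statement follows from \eqref{norm}.

The module $I_0=D(fC_0)$ is the injective hull of $s_0$, and $V_0=\Hom_K(I_0,C_0f)$. Hence $\Ext^2_{C_0^e}(C_0,V_0)\simeq\Ext^2_{C_0}(I_0,C_0f)$. Under this isomorphism, tensoring with $s_0$ becomes the restriction map to $\Ext^2_{C_0}(s_0,C_0f)=K$. This map is onto, because $C_0f$ has injective dimension at most two. Choose $\gamma_0\in\Ext^2_{C_0^e}(C_0,V_0)$ with non-zero image.

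Put $V=V_0\otimes V_0$, $\mu=\mu_0\otimes\mu_0$ and $\gamma=\gamma_0\otimes\gamma_0\colon C\to\Sigma^4V$. Then $\gamma\Lotimes_Cs\neq0$, and $\mu\gamma=0$ by lemma \ref{zero}. So $\gamma$ lifts to a morphism $\beta\colon C\to\Sigma^3L$ in $\D^b(C^e)$, where $L$ is the cone of $\mu$. As $V$ is a projective bimodule, $C\to L$ is an isomorphism in $\B(C)$.

The map $\mu\otimes_Cs$ is the projective cover of $s$, so $L\Lotimes_Cs\simeq\Sigma\Omega s$. Thus $\beta\Lotimes_Cs$ is an element of $\Ext^4_C(s,\Omega s)$, which is non-zero since it lifts $\gamma\Lotimes_Cs$. By \eqref{norm}, the kernel of $\Ext^4_C(s,\Omega s)\to\Tate^4_C(s,\Omega s)$ is a quotient of
\[
H^4(\Sigma^{-4}Ds\Lotimes_C\Omega s)=Ds\otimes_C\Omega s\simeq D\Ext^1_C(s,s)=0.
\]
Therefore $\beta_s\neq0$.
\end{proof}

\section{Gluing over the $3$-sphere}

Consider the poset with four levels of two elements each, where every element is smaller than all those on higher levels. Its order complex is a $3$-sphere. Let $A$ be its incidence algebra, and let $M$ be the constant representation, with $K$ at each vertex and identity maps. The algebra $A$ has finite global dimension and is perfect as a bimodule.

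Computed with the reduced bar resolution relative to the vertex idempotents, both $\HH^*(A)$ and $\Ext^*_A(M,M)$ are the cohomology of the simplicial cochain complex of the order complex (cf. \cite{GS}). Evaluation on $M$ identifies the two complexes. Hence
\begin{equation}\label{sphere}
\HH^3(A)=Kb,\qquad\Ext^*_A(M,M)=K\oplus Kb_M,\qquad b_M\neq0.
\end{equation}

Let $T=C\ltimes DC$ be the trivial extension, graded with $DC$ in degree $1$. Let $\sigma$ be the automorphism which is the identity on $C$ and multiplies $DC$ by $2$. We regard $s$ as a $T$-module in degree $0$, so that $\Tate^*_T(s,s)$ has an internal grading. By Happel's embedding \cite[Chapter II]{Ha}, the functor from $\D^b(C)$ to the stable category of graded $T$-modules is fully faithful. So the part of internal degree $0$ is $\Ext^*_C(s,s)=K$. Twisting by $\sigma$ multiplies the part of internal degree $j$ by $2^{\pm j}$.

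Put
\[
C_A=C\otimes A,\qquad R=T\otimes A,\qquad X=s\otimes A.
\]
Both algebras are Gorenstein, and $R$ is perfect over its subalgebra $C_A$ on each side. So induction and restriction are adjoint functors between their singularity categories. We denote restriction by $Y\mapsto Y|$. Likewise, $R\Lotimes_{C_A}-\Lotimes_{C_A}R$ is a functor from $\B(C_A)$ to $\B(R)$.

Let $U$ be the bimodule $R$ with its right action twisted by $\sigma\otimes1$. As $\sigma$ is the identity on $C$, we have $(UY)|=Y|$ for every $Y$. Since $DC$ kills $s$, this identification gives $UX=X$ over $R$. The multiplication maps $r\otimes r'\mapsto rr'$ and $r\otimes r'\mapsto r(\sigma\otimes1)(r')$ define morphisms $m_1$ and $m_2$ from $R\Lotimes_{C_A}R$ to $R$ and to $U$.

In $\B(C_A)$ we have two morphisms $C_A\to\Sigma^3C_A$, namely
\[
\beta_1=\beta\otimes1+1\otimes b,\qquad\beta_2=\beta\otimes1.
\]
We use the same names for the morphisms obtained by inducing them to $\B(R)$, and define $F$ by the triangle
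\[
\Sigma^{-3}(R\Lotimes_{C_A}R)\xrightarrow{(m_1\beta_1,\,-m_2\beta_2)}R\oplus U\longrightarrow F\longrightarrow\Sigma^{-2}(R\Lotimes_{C_A}R).
\]
By adjunction, for $Y,Y'\in\Dsg(R)$ there is a natural long exact sequence
\begin{multline}\label{Fseq}
\cdots\to\Tate^i_R(FY,Y')\xrightarrow{\ \pi\ }\Tate^i_R(Y,Y')\oplus\Tate^i_R(UY,Y')\\
\xrightarrow{\ \rho\ }\Tate^{i+3}_{C_A}(Y|,Y'|)\to\Tate^{i+1}_R(FY,Y')\to\cdots,
\end{multline}
where $\rho(g_1,g_2)=g_1|\circ\beta_{1,Y|}-g_2|\circ\beta_{2,Y|}$.

Choose $F$ to be a bimodule which is projective on each side, and put $\Lambda=\left(\begin{smallmatrix}R&0\\F&R\end{smallmatrix}\right)$. The class $b$ vanishes on the projective module $A$, so $\beta_1$ and $\beta_2$ both take the value $\beta_s\otimes1$ on $X|$. Hence $\rho(\mathrm{id}_X,\mathrm{id}_X)=0$, and there is $\varphi\colon FX\to X$ with $\pi(\varphi)=(\mathrm{id}_X,\mathrm{id}_X)$. By lemma \ref{triangular}, there is a Gorenstein projective $\Lambda$-module $Z$ with $p_1Z=p_2Z=X$ and $\varphi_Z=\varphi$.

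\begin{lemma}\label{TateZ}
We have $\Tate^i_\Lambda(Z,Z)=0$ for $i\neq0,-1$. The functor $p_1$ identifies the algebra $\Tate^0_\Lambda(Z,Z)$ with the subalgebra $A^{\op}=\End_A(A)$ of $\Tate^0_R(X,X)$, and $\Tate^{-1}_\Lambda(Z,Z)$ is isomorphic to the regular bimodule over it.
\end{lemma}
\begin{proof}
By \eqref{kunneth}, we can write $H=\Tate^*_R(X,X)=A^{\op}\oplus H'$, where $H'$ is the sum of the parts of non-zero internal degree. Also $J=\Tate^*_{C_A}(X|,X|)=J^0\oplus J^3$, with $J^0=A^{\op}$ and $J^3=\beta_s\otimes A^{\op}$.

Let $\delta\colon H\oplus H\to\Tate^*_R(FX,X)$ be the map in lemma \ref{triangular}. Then
\[
\pi\delta(f_1,f_2)=(f_1-f_2,\ \sigma f_1-f_2),
\]
where $\sigma$ denotes twisting. It is the identity on $A^{\op}$, and $\sigma-1$ is invertible on $H'$. So $\pi\delta$ has as kernel the diagonal $\Delta\subseteq A^{\op}\oplus A^{\op}$, and as image $\Delta\oplus H'\oplus H'$.

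As $\rho\pi=0$, the map $\rho$ kills $H'\oplus H'$. On $A^{\op}\oplus A^{\op}$ it is given by $(g_1,g_2)\mapsto\beta_s\otimes(g_1-g_2)$, with kernel $\Delta$ and image $J^3$. It follows from \eqref{Fseq} that $\pi\delta$ and $\pi$ have the same image, and that $\ker\pi\simeq J^0$ lies in degree $-2$. Since $\Delta$ lies in degree $0$, we get $\delta(\Delta)=0$. Therefore $\delta$ has kernel $\Delta$ in degree $0$ and cokernel $J^0$ in degree $-2$.

The result now follows from lemma \ref{triangular}. The isomorphism $J^0\simeq\Tate^{-1}_\Lambda(Z,Z)$ is a composite of two natural connecting maps, so it is a bimodule isomorphism.
\end{proof}

The class $b$ has left no trace in the groups just computed. It is detected by the following lemma.

\begin{lemma}\label{nolift}
There is no exact functor $\Psi\colon\per A\to\Dsg(\Lambda)$ with $\Psi A=Z$ which induces the isomorphism $A^{\op}\simeq\Tate^0_\Lambda(Z,Z)$ of lemma \ref{TateZ}.
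\end{lemma}
\begin{proof}
Suppose that $\Psi$ exists, and put $Z'=\Psi M$ and $W=(p_1Z')|$. Let $M_\bullet$ be a finite projective resolution of $M$. Both $W$ and $s\otimes M$ are convolutions of the complex $s\otimes M_\bullet$ in $\Dsg(C_A)$. Convolutions of a bounded complex are unique up to isomorphism if there are no morphisms of negative degree between its terms \cite[Section 1]{Or1}. This is the case here, because $J^i=0$ for $i<0$. So $W\simeq s\otimes M$.

The two components $\varphi_1\colon p_1\to p_2$ and $\varphi_2\colon Up_1\to p_2$ of $\pi(\varphi)$ are morphisms of exact functors. They are invertible on $Z$, and hence on $Z'$, which lies in the thick subcategory generated by $Z$. The equation $\rho\pi(\varphi_{Z'})=0$ therefore gives $\beta_{1,W}=u\circ\beta_{2,W}$ for some automorphism $u$ of $\Sigma^3W$.

By \eqref{kunneth}, \eqref{sphere} and proposition \ref{beta}, $W$ has only scalar endomorphisms, and $\beta_s\otimes1$ and $1\otimes b_M$ are linearly independent in $\Tate^3_{C_A}(W,W)$. This contradicts $\beta_s\otimes1+1\otimes b_M=u(\beta_s\otimes1)$.
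\end{proof}

\section{An exceptional module orthogonal to the projectives}

Let $G=\Lambda\oplus Z$ and $\Gamma_0=\End_\Lambda(G)^{\op}$. From now on, $e\in\Gamma_0$ is the idempotent corresponding to $\Lambda$. By lemma \ref{TateZ} we have $\Gamma_0/\Gamma_0e\Gamma_0=A$, so $M$ is a $\Gamma_0$-module.

Since $Z$ is Gorenstein projective, the same lemma gives $\RHom_\Lambda(G,G)=\Gamma_0$. The functor $\RHom_\Lambda(G,-)$ is right adjoint to multiplication by $e$, because $G=e\Gamma_0$. Hence
\begin{equation}\label{perp}
\RHom_{\Gamma_0}(M,\Gamma_0)\simeq\RHom_\Lambda(eM,G)=0.
\end{equation}

Let $P$ be the derived quotient of $\Gamma_0$ by $e$. Comparing (D1) with \eqref{norm}, we see that $H^*P\simeq\Tate^*_\Lambda(G,G)$ as $\Gamma_0$-bimodules. Thus
\[
H^*P\simeq A\otimes K[\varepsilon]/(\varepsilon^2),\qquad\deg\varepsilon=-1.
\]
We replace $P$ by a minimal $A_\infty$-model on this graded algebra (see \cite{Ke}). For degree reasons, the only possible higher product is
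\[
m_3(a_1,a_2,a_3)=\kappa(a_1,a_2,a_3)\,\varepsilon\qquad(a_1,a_2,a_3\in A),
\]
where $\kappa$ is a Hochschild $3$-cocycle of $A$.

\begin{lemma}\label{kappa}
The class of $\kappa$ is a non-zero multiple of $b$.
\end{lemma}
\begin{proof}
Otherwise $\kappa$ is a coboundary, by \eqref{sphere}. Then there is an $A_\infty$-morphism $A\to P$ which induces the identity on $H^0$. It gives an exact functor $\per A\to\per P$ sending $A$ to $P$.

Multiplication by $e$ sends $\Gamma_0$ to $G$ and $\Gamma_0e$ to $\Lambda$. By (D3), it induces an exact functor $\per P\to\Dsg(\Lambda)$ sending $P$ to $Z$. The composite of the two functors contradicts lemma \ref{nolift}.
\end{proof}

\begin{lemma}\label{exceptional}
The module $M$ is exceptional in $\D^b(\Gamma_0)$.
\end{lemma}
\begin{proof}
By (D2), we have to compute $\Ext^*_P(M,M)$. It is the cohomology of the bar complex $\prod_n\Hom_K((\Sigma P)^{\otimes n},\End_KM)$, which is a dg algebra under the cup product.

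A cochain with $n$ arguments, of which $j$ lie in $A\varepsilon$, has degree $n+j$. The differential is a sum $d_0+d_1$ of two derivations. Here $d_0$ is the bar differential of the graded algebra $H^*P$, and it preserves $j$. The derivation $d_1$ inserts $m_3$, and it lowers $j$ by one. The filtration by $j$ is finite in each degree. So it gives a convergent multiplicative spectral sequence, whose first page is
\[
\Ext^*_{H^*P}(M,M)=\Ext^*_A(M,M)\otimes K[v],\qquad\deg v=2.
\]

The class $v$ is represented by the cochain with one argument which sends $a+a'\varepsilon$ to the action of $a'$ on $M$. Hence $d_1v=\pm\kappa_M$. By lemma \ref{kappa}, this is $cb_M$ with $c\neq0$. By \eqref{sphere}, the first page has a basis formed by the $v^j$ and the $b_Mv^j$, with $j\geq0$, and
\[
d_1(v^j)=jc\,b_Mv^{j-1}.
\]
As $K$ has characteristic zero, the second page is $K$.
\end{proof}

\begin{thm}\label{simple}
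There is a finite dimensional algebra $\Gamma$ with a one-dimensional module $S$ such that $\RHom_\Gamma(S,S)=K$ and $\RHom_\Gamma(S,\Gamma)=0$.
\end{thm}
\begin{proof}
Let $\Gamma=\left(\begin{smallmatrix}K&0\\M&\Gamma_0\end{smallmatrix}\right)$ be the one-point extension. Its modules are triples $(Y_1,Y_2,M\otimes Y_1\to Y_2)$, and $\Gamma=(K,M)\oplus(0,\Gamma_0)$. Let $S=(K,0)$. The exact sequence $0\to(0,M)\to(K,M)\to S\to0$ gives a triangle
\[
\RHom_\Gamma(S,Y)\to Y_1\to\RHom_{\Gamma_0}(M,Y_2)\to\Sigma\RHom_\Gamma(S,Y).
\]
For $Y=S$, the first term is $K$. It vanishes for $Y=(0,\Gamma_0)$ by \eqref{perp}, and for $Y=(K,M)$ by lemma \ref{exceptional}.
\end{proof}

\section{Derived categories inside stable module categories}

Let $\Pi$ be any finite dimensional algebra, and put $\Gamma'=\Gamma\otimes\Pi$. Consider the symmetric algebra
\[
B=\Gamma'\ltimes D\Gamma',\qquad\text{and its double cover}\qquad B_2=\begin{pmatrix}\Gamma'&D\Gamma'\\D\Gamma'&\Gamma'\end{pmatrix},
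\]
in which the product of two off-diagonal entries is zero. We grade $B$ by placing $D\Gamma'$ in degree $1$. The $B_2$-modules are the $\mathbb{Z}/2$-graded $B$-modules, and $B_2$ is selfinjective.

The action of $\Gamma$ on $S$ gives surjections $B\to\Gamma'\to\Pi$. For $Y\in\D^b(\Pi)$, we denote by $\iota Y=S\otimes Y$ its restriction to $B$, placed in internal degree $0$. Recall that an ideal $I$ of $B$ is \textit{stratifying} if it is generated by an idempotent and $\D^b(B/I)\to\D^b(B)$ is fully faithful \cite{CPS}.

\begin{thm}\label{main}
For every finite dimensional algebra $\Pi$, the following hold.
\begin{enumerate}
\item The kernel of $B\to\Pi$ is a stratifying ideal.
\item For $Y,Y'\in\D^b(\Pi)$, we have
\[
\Hom_{\stmod B}(\iota Y,\iota Y')\simeq\Hom_{\D^b(\Pi)}(Y,Y')\oplus D\Hom_{\D^b(\Pi)}(Y',\Sigma^{-1}Y).
\]
\item The functor $\iota$ induces a triangle equivalence from $\D^b(\Pi)$ onto a thick subcategory of $\stmod B_2$.
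\end{enumerate}
\end{thm}
\begin{proof}
By theorem \ref{simple} and the K\"unneth formula,
\[
\RHom_{\Gamma'}(S\otimes Y,S\otimes Y')\simeq\RHom_\Pi(Y,Y'),\qquad\RHom_{\Gamma'}(S\otimes Y,\Gamma')=0.
\]
The dual of the second complex is $D\Gamma'\Lotimes_{\Gamma'}(S\otimes Y)$. Its vanishing shows that $B\Lotimes_{\Gamma'}(S\otimes Y)\to\iota Y$ is an isomorphism. By adjunction,
\begin{equation}\label{ff}
\RHom_B(\iota Y,\iota Y')\simeq\RHom_\Pi(Y,Y'),
\end{equation}
and this complex lies in internal degree $0$.

So $\D^b(\Pi)\to\D^b(B)$ is fully faithful. If $I$ is the kernel of $B\to\Pi$, then $I/I^2\simeq D\Ext^1_B(\Pi,D\Pi)=0$. An idempotent ideal of a finite dimensional algebra is generated by an idempotent. This proves (1).

As a graded bimodule, $B$ is isomorphic to $DB$ with its degrees raised by one. Hence
\[
\RHom_B(\iota Y,B)\Lotimes_B\iota Y'\simeq D\RHom_B(\iota Y',\iota Y)\simeq D\RHom_\Pi(Y',Y)
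\]
lies in internal degree $1$. The map \eqref{norm} preserves internal degrees, so it is zero on cohomology. Together with \eqref{ff} this proves (2). It also shows that the two summands in (2) have internal degrees $0$ and $1$, and that the first one is included by the functor $\iota$.

The morphisms between $\iota Y$ and $\iota Y'$ in $\stmod B_2$ are those of even internal degree. So the exact functor $\D^b(\Pi)\to\stmod B_2$ is fully faithful. Its image is thick, because $\D^b(\Pi)$ is idempotent complete.
\end{proof}

By (2), no non-zero $\Pi$-module is projective over $B$. In particular, a non-zero algebra $\Pi$ is never a direct factor of $B$ through this quotient. Statement (3) extends to dg algebras, by means of the next lemma.

\begin{lemma}\label{directed}
Let $\mathcal{A}$ be a dg category whose objects $1,\ldots,n$ form an exceptional sequence, with finite dimensional total cohomology. Then $\mathcal{A}$ is quasi-equivalent to a full subcategory of the dg derived category of an algebra $\Pi$ of finite global dimension, with objects in $\D^b(\Pi)$.
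\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Up to quasi-equivalence, $\mathcal{A}$ is determined by its full subcategory $\mathcal{A}'$ on $1,\ldots,n-1$ and the perfect $\mathcal{A}'$-module $\mathcal{A}(-,n)$. Realise $\mathcal{A}'$ by objects $Y_1,\ldots,Y_{n-1}$ of $\D^b(\Pi')$. Then this module is represented by a bounded complex $Y$ of $\Pi'$-modules.

Let $\Theta$ be the path algebra of a sufficiently long linearly oriented quiver of type $A$, modulo the paths of length two. We may view $Y$ as a module $\widetilde Y$ over $\Pi'\otimes\Theta$. The simple $\Theta$-module $L$ at the source is exceptional, and its minimal projective resolution shows that $\RHom_\Theta(L,\widetilde Y)$ is a shift of $Y$. So the objects $Y_i\otimes L$ again realise $\mathcal{A}'$, and a shift of $\widetilde Y$ represents $\mathcal{A}(-,n)$ on them.

Let $\Pi$ be the one-point extension of $\Pi'\otimes\Theta$ by $\widetilde Y$. The objects $Y_i\otimes L$ and a shift of the new indecomposable projective module realise $\mathcal{A}$.
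\end{proof}

\begin{cor}\label{dg}
Suppose that $K$ is algebraically closed. The perfect derived category of every finite dimensional dg algebra is a thick subcategory of the stable module category of a finite dimensional selfinjective algebra.
\end{cor}
\begin{proof}
By a theorem of Orlov \cite[Section 2]{Or2}, such a category embeds fully faithfully in the perfect derived category of a finite dimensional dg algebra with a full exceptional collection. Apply lemma \ref{directed} and theorem \ref{main}.
\end{proof}

\section{Spherical objects and Hom-configurations}

In this section $K$ is algebraically closed. The category $\sfT_w$ is then the unique idempotent complete algebraic triangulated category which is classically generated by a $w$-spherical object \cite[Theorem 2.1]{KYZ}.

\begin{thm}\label{Tw}
Let $w\neq0$ be an integer.
\begin{enumerate}
\item $\sfT_w$ is a thick subcategory of the stable module category of a finite dimensional selfinjective algebra.
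\item The algebra can be chosen symmetric if and only if $w=-1$. In this case the spherical object can be chosen to be a simple module.
\end{enumerate}
\end{thm}
\begin{proof}
We have $\sfT_w\simeq\per K[t]/(t^2)$, with $t$ in degree $w$. So (1) is a case of corollary \ref{dg}.

The stable category of a symmetric algebra is $(-1)$-CY. So the set of degrees $\{0,w\}$ must be stable under $i\mapsto-1-i$, which forces $w=-1$. Conversely, take $\Pi=K$ in theorem \ref{main}. By part (2) of that theorem, the simple module $S$ is $(-1)$-spherical in $\stmod(\Gamma\ltimes D\Gamma)$.
\end{proof}

\begin{ex}
For $w=-m\leq-1$, corollary \ref{dg} is not needed. Let $\Pi$ be the cyclic Nakayama algebra with $m+1$ simple modules and radical square zero. Consider the complex $P_0\to P_1\to\cdots\to P_m$ of its indecomposable projectives, with non-zero differentials. Its endomorphism complex has $K^{m+1}$ in degree $0$, mapping onto $K^m$ in degree $1$, and one further copy of $K$ in degree $-m$, given by $P_m\to P_0$. So this complex is $(-m)$-spherical, and $\sfT_{-m}$ is a thick subcategory of $\stmod B_2$.

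Therefore all the $m$-Hom-configurations of $\sfT_{-m}$, as classified in \cite{CS}, are realised by modules over this one algebra. By \cite[Theorem 5.1]{CS}, its stable category also contains the orbit categories $\C_m(A_n)$, for all $n$ at once, as full additive subcategories.
\end{ex}

\begin{ex}
Let $B=\Gamma\ltimes D\Gamma$. The simple modules form a finite simple-minded system in $\stmod B$, which contains the $(-1)$-spherical object $S$. The same object belongs to the infinite collection $\{\Omega^{2i}S\mid i\in\mathbb{Z}\}$ of pairwise orthogonal stable bricks, none of which has self-extensions in positive degrees. This collection is the Hom-configuration of $\sfT_{-1}$ formed by the mouth of one component of its AR-quiver \cite[Section 3]{CS}.
\end{ex}

\begin{remark}
The characteristic of $K$ was used in two ways. Sections 3 and 4 need a scalar of infinite multiplicative order, and lemma \ref{exceptional} needs every positive integer to be invertible. The second use is essential for this construction: in characteristic $p$ the class $v^p$ would survive. We do not know whether theorem \ref{main} holds in positive characteristic.
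\end{remark}

\end{document}
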